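\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemmy}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\abs}[1]{\lvert{#1}\rvert}
\newcommand{\norm}[1]{\lVert{#1}\rVert}
\newcommand{\lle}{\preccurlyeq}

\title[The optimal dimension exponent]{The optimal dimension exponent in the sup-norm problem beyond the newform}
\author{Claude}
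\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Phi^2$ be the sum of $\abs{\phi}^2$ over an orthonormal basis of a $d$-dimensional $\GL_2(\Z_p)$-type in a cuspidal representation with spectral parameter of size $T$. For the small types in twist minimal representations Assing proved $\norm{\Phi}_\infty\ll d^{11/12+\epsilon}T^{1/2+\epsilon}$. We improve this to $(dT)^{5/12+\epsilon}+d^{1/2+\epsilon}T^{23/60+\epsilon}$. The exponent $\frac12$ of $d$ is optimal, and we obtain it for all types of all levels. For $d\geq T^{4/3}$ we also determine the true size $d^{1/2}T^{1/6}$ in both aspects, outside a small exceptional set of representations.
\end{abstract}

\maketitle

\section{Introduction}

An $L^2$-normalised Laplace eigenfunction with spectral parameter of size $T$ on a hyperbolic surface is $O(T^{1/2})$ on compact sets. The sup-norm problem consists in saving a power of $T$ over this local bound. Iwaniec and Sarnak \cite{IS} did so for Hecke eigenforms on arithmetic surfaces, where their amplification method produces $T^{5/12+\epsilon}$. The same exponent appears in the hybrid bounds for newforms of growing level \cite{Te, Saha, AT}, and we are not aware of a published improvement for general Hecke--Maa\ss\ forms.

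A more recent variant lets the dimension of a $K$-type grow. It was introduced at the archimedean place by Blomer, Harcos, Maga and Mili\'cevi\'c \cite{BHMM} (see \cite{BHMM2} for $\GL_n$) and at a finite place by Assing \cite{As}. Here we determine the correct exponent in Assing's problem. We also show that a large dimension helps in the spectral aspect, where it leads to exponents below $\frac{5}{12}$.

\subsection{Set-up and main results}

Let $G=\GL_2$, with centre $Z$, and let $\A$ be the adele ring of $\Q$. Let $\pi$ be a cuspidal automorphic representation of $G(\A)$ with unitary central character $\omega_\pi$. Inner products refer to the probability measure on $Z(\A)G(\Q)\backslash G(\A)$. For $q\in\N$ put
\[
K=SO(2)\times G(\widehat{\Z}),\qquad K(q)=SO(2)\times\{k\in G(\widehat{\Z})\colon k\equiv 1 \bmod q\}.
\]
We assume that $\pi^{K(q)}\neq\{0\}$, write $t_\pi$ for the spectral parameter and set $T=1+\abs{t_\pi}$. To a $K$-stable subspace $V\subset\pi^{K(q)}$ with orthonormal basis $\phi_1,\ldots,\phi_d$ we attach
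\[
\Phi(g)=\Big(\sum_{i=1}^d\abs{\phi_i(g)}^2\Big)^{\frac12}.
\]

We speak of the \emph{minimal case} if $\pi$ is unramified at all primes but $p$, the component $\pi_p$ is twist minimal, $q$ is the least power of $p$ with $\pi^{K(q)}\neq\{0\}$, and $V=\pi^{K(q)}$. Then $V$ is irreducible and $d\asymp q$. In this case, and for $p>3$, \cite[Theorem~1.1]{As} states that
\begin{equation}\label{eq:assing}
\norm{\Phi}_\infty\ll T^{\frac12+\epsilon}d^{\frac{11}{12}+\epsilon},
\end{equation}
with $\frac56$ in place of $\frac{11}{12}$ unless $\pi_p$ is supercuspidal of odd conductor exponent. Bounds for individual forms can also be used, because $\Phi(g)^2=d\int_K\abs{\phi_1(gk)}^2dk$. Where they apply, the results of \cite{Co,HNS,KNS,AT} give at best the exponent $\frac34$ for $d$ in this way.

\begin{theorem}\label{th:main}
In the minimal case we have, for every prime $p$,
\[
(dT)^{-\epsilon}d^{\frac12}T^{\frac16}\ll_\epsilon\norm{\Phi}_\infty\ll_\epsilon (dT)^{\epsilon}\Big((dT)^{\frac5{12}}+d^{\frac12}T^{\frac{23}{60}}\Big).
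\]
\end{theorem}

Thus $\norm{\Phi}_\infty=d^{1/2+o(1)}$ for bounded $T$. For $d=1$ we recover the bound of Iwaniec and Sarnak. For $d\geq T^{2/5}$ the second term dominates, and the spectral exponent is $\frac{23}{60}=0.3833\ldots$. At a small cost in this exponent all assumptions on the ramification can be dropped.

\begin{theorem}\label{th:general}
Let $q\in\N$ be arbitrary and let $V\subset\pi^{K(q)}$ be any irreducible $K$-module. Then
\[
d^{\frac12}\leq\norm{\Phi}_\infty\ll_\epsilon (qT)^{\epsilon}\Big((dT)^{\frac5{12}}+d^{\frac12}T^{\frac25}\Big).
\]
For the restriction of $\Phi$ to a fixed compact set the upper bound holds with $\frac38$ in place of $\frac25$.
\end{theorem}

Since $\Phi^2$ is additive in $V$, it follows that $\norm{\Phi}_\infty\ll (qT)^\epsilon d^{1/2}T^{5/12}$ for reducible $V$ as well.

We expect the lower bound in Theorem~\ref{th:main} to be the truth. On average we can prove this when $q\geq T^{4/3}$. For $T_0\geq1$ let $\mathcal{A}(q,T_0)$ be the set of $\pi$ as above with trivial central character, conductor dividing $q^2$ and $T\leq T_0$. Weyl's law for this family has a main term of size about $(qT_0)^2$.

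\begin{theorem}\label{th:average}
Let $\Phi_\pi$ be attached to $V=\pi^{K(q)}$. For all $q\in\N$ and $T_0\geq 1$,
\[
\frac{1}{(qT_0)^2}\sum_{\pi\in\mathcal{A}(q,T_0)}\norm{\Phi_\pi}_\infty^4\ll_\epsilon (qT_0)^{\epsilon}\Big(q^2T_0^{\frac23}+qT_0^2\Big).
\]
\end{theorem}

\begin{cor}\label{cor}
Let $p$ be odd, $m\geq1$, $q=p^m\geq T_0^{4/3}$ and $\delta>0$. Consider the $\pi$ in the minimal case with this $q$ and with $T_0/2\leq T\leq T_0$, up to twists of conductor dividing $q$. With $O_\delta((qT_0)^{2-\delta})$ exceptions they satisfy
\[
(dT)^{-\delta}\ll_\delta\frac{\norm{\Phi}_\infty}{d^{1/2}T^{1/6}}\ll_\delta (dT)^{\delta}.
\]
\end{cor}

Let us explain where the exponents come from. Given $g$, we may choose the basis so that $\phi_2,\ldots,\phi_d$ vanish at $g$. Then $\Phi(g)=\abs{\phi_1(g)}$, so the local bound for $\Phi$ is $(dT)^{1/2}$ rather than $dT^{1/2}$. Accordingly our test function is not the character of $V$, as in \cite{As}, but one matrix coefficient, as in \cite{Ma,Saha}. Near the cusp the corresponding gain comes from the orthogonality of vector-valued Fourier coefficients in different classes modulo $q$.

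The matrix coefficient now depends on the point and is unknown to us, so pointwise estimates like those in \cite{HS} are not available. Instead we bound its mean square over the geometric side by a second spectral expansion. Running the pre-trace formula backwards also occurs in \cite{BHMM2}, there for a counting problem. For an amplifier of length $L$ we get, on compact sets,
\[
d^{-1}\Phi^2\ll (qT)^\epsilon\big(TL^{-1}+T^{\frac12}L^2d^{-\frac12}+T^{\frac12}L\big),
\]
to be compared with $TL^{-1}+T^{1/2}L^2$ in \cite{IS}. At height $y$ the last term loses up to $y^{1/2}$, which turns $\frac38$ into $\frac25$. In the minimal case we recover most of this loss with an amplifier on two scales, the shorter of which sees only upper triangular matrices.

The lower bound is the transition peak of the Bessel function, as in \cite{Sar,Te2}. For Theorem~\ref{th:average} we linearise shifted convolution sums by the Hecke relations, as in \cite{LS}, and apply the spectral large sieve.

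\begin{rem}
We do not prove the upper bound $d^{1/2+\epsilon}T^{1/6+\epsilon}$ for every $\pi$. For $d=1$ this would be the conjectured optimal sup-norm bound on the modular surface.
\end{rem}

Throughout, $\epsilon>0$ is fixed and arbitrarily small, and $A\lle B$ means $A\ll_\epsilon(qT)^{O(\epsilon)}B$.

\section{Preliminary considerations}

A unitary twist by a power of $\abs{\det}$ does not change $\Phi$, so we assume that $\omega_\pi$ is trivial on $\R_{>0}$. For positive $n$ coprime to $q$ let $\lambda(n)=\lambda_\pi(n)$ be the Dirichlet coefficients of $L(s,\pi)$ in the analytic normalisation.

\subsection{Local considerations}

Put $\Q_q=\prod_{l\mid q}\Q_l$ and $\Z_q=\prod_{l\mid q}\Z_l$, and give $\Z_q^\times$ volume one. The Kirillov model of $\bigotimes_{l\mid q}\pi_l$ with respect to the standard unramified character provides a linear isometry
\[
\pi^{K(q)}\to L^2(\Q_q^\times),\qquad \phi\mapsto\xi_\phi.
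\]
Each $\xi_\phi$ is supported in $q^{-1}\Z_q$ and invariant under the units congruent to $1$ modulo $q$. For $s\mid q^\infty$ and $u\in\Z_q^\times$ set
\[
w(s)=\frac1d\sum_{i=1}^d\abs{\xi_{\phi_i}(su/q)}^2.
\]
This is independent of $u$, because $V$ is $K$-stable. Hence
\begin{equation}\label{eq:wsum}
\sum_{s\mid q^\infty}w(s)=1.
\end{equation}
Theorem~\ref{th:general} needs no further local information. For Theorem~\ref{th:main} we quote the following from \cite[Lemma~2.2 and Section~3.2]{As}. As noted in the introduction of that paper, these parts do not use $p>3$.

\begin{lemmy}\label{lm:local}
In the minimal case $V$ is irreducible, $d\asymp q$ and $w(s)\ll q^\epsilon s^{-1}$.
\end{lemmy}

\subsection{A generating domain}

Let $\Gamma=\SL_2(\Z)$ and let $\Fc\subset\Hb$ be its standard fundamental domain. Write $n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and identify $z=x+iy$ with $g_z=\left(\begin{smallmatrix}y&x\\0&1\end{smallmatrix}\right)\in G(\R)$. We work with
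\[
F=d^{-\frac12}(\phi_1,\ldots,\phi_d)^t\colon G(\A)\to\C^d.
\]
For $k\in G(\widehat{\Z})$ we have $F(gk)=\sigma(k)^{-1}F(g)$, where $\sigma$ is the unitary representation of $G(\Z/q\Z)$ contragredient to $V$. By strong approximation,
\begin{equation}\label{eq:F}
F(\gamma z)=\sigma(\gamma)F(z)\quad(\gamma\in\Gamma),\qquad \int_\Fc\norm{F(z)}^2\frac{dx\,dy}{y^2}=\operatorname{vol}(\Fc),
\end{equation}
and
\begin{equation}\label{eq:domain}
\norm{\Phi}_\infty^2=d\sup_{z\in\Fc}\norm{F(z)}^2=d\sup_{z\in\Hb}\norm{F(z)}^2\geq d.
\end{equation}

\subsection{Hecke operators}

For a finite-dimensional unitary representation $\tau$ of $G(\Z/q\Z)$ let $L^2(\tau)$ be the space of vector-valued functions on $\Hb$ with $f(\gamma z)=\tau(\gamma)f(z)$ for $\gamma\in\Gamma$ that are square integrable on $\Fc$. Let $M(n)$ be the set of integral matrices of determinant $n$. For $(n,q)=1$ put
\[
\Tc_nf(z)=n^{-\frac12}\sum_{\gamma\in\Gamma\backslash M(n)}\tau(\gamma)^{-1}f(\gamma z).
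\]
The coordinates of $f$ lift to $K(q)$-invariant functions on $\R_{>0}G(\Q)\backslash G(\A)$, on which $\Tc_n$ is the usual Hecke operator. In particular $F$ is an eigenfunction, with eigenvalue of modulus $\abs{\lambda(n)}$. Viewing integers as scalar matrices, we have
\begin{equation}\label{eq:hecke}
\Tc_n^*=\tau(n)\Tc_n,\qquad \Tc_m\Tc_n=\sum_{h\mid(m,n)}\tau(h)^{-1}\Tc_{mn/h^2}.
\end{equation}
The next estimate is well known. We will use it for $\pi$ and for other representations.

\begin{lemmy}\label{lm:eighth}
If $\pi'$ is unitary cuspidal and has a non-zero $K(q)$-fixed vector, then for $X\geq1$
\[
\sum_{n\leq X,\ (n,q)=1}\abs{\lambda_{\pi'}(n)}^8\ll_\epsilon X\big(qX(1+\abs{t_{\pi'}})\big)^\epsilon.
\]
By H\"older's inequality the same holds for the first and second moments.
\end{lemmy}
\begin{proof}
Let $a_l\geq1$ be the larger modulus of the Satake parameters at $l\nmid q$. Then $\abs{\lambda_{\pi'}(l^k)}\leq(k+1)a_l^k$ and $a_l^8\ll1+\abs{\lambda_{\pi'}(l^4)}^2$. Also $a_l^8\leq l^{7/8}$ by \cite[Appendix~2]{Kim}. Therefore
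\[
\log\sum_{(n,q)=1}\frac{\abs{\lambda_{\pi'}(n)}^8}{n^{1+\epsilon}}\ll\sum_{l\nmid q}\frac{1+\abs{\lambda_{\pi'}(l^4)}^2}{l^{1+\epsilon}}.
\]
By \cite{Kim}, $\operatorname{Sym}^4\pi'$ is an isobaric sum of unitary cuspidal representations $\Pi$. So the right hand side is $\ll\log\zeta(1+\epsilon)+\sum_\Pi\log L^{(q)}(1+\epsilon,\Pi\times\widetilde{\Pi})$. By \cite[Theorem~2]{Li} these $L$-values are bounded by an arbitrarily small power of $q(1+\abs{t_{\pi'}})$.
\end{proof}

\section{The Whittaker bound}

\subsection{The expansion}

Put
\[
U(x)=\cosh(\pi t_\pi)^{\frac12}K_{it_\pi}(2\pi\abs{x}),\qquad W(x)=\abs{x}^{\frac12}U(x),
\]
and let $\lambda(-n)=\pm\lambda(n)$ according to the parity of $\pi_\infty$. Every $\phi\in\pi^{K(q)}$ has the expansion
\begin{equation}\label{eq:whit}
\phi(z)=\kappa\sum_{s\mid q^\infty}\sum_{\substack{n\neq0\\(n,q)=1}}\xi_\phi\Big(\frac{sn}q\Big)\frac{\lambda(n)}{\sqrt{\abs n}}W\Big(\frac{sny}q\Big)e\Big(\frac{snx}q\Big),
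\end{equation}
where $\kappa$ does not depend on $\phi$. By Rankin--Selberg theory \cite[Section~4]{LM} we have $\abs{\kappa}^{-2}\asymp q^{o(1)}L(1,\pi,\operatorname{Ad})$. Hence $\abs{\kappa}^{\pm1}\lle1$ by \cite{HL,Li}. It follows that
\begin{equation}\label{eq:coeff}
F(z)=\sum_{m\neq0}c(m)W\Big(\frac{my}q\Big)e\Big(\frac{mx}q\Big),\qquad \norm{c(sn)}^2=\abs{\kappa}^2w(s)\frac{\abs{\lambda(n)}^2}{\abs n}.
\end{equation}

For $v\in\C^d$ and $a\in\Z/q\Z$ let $v_a$ be the projection of $v$ to the $e(a/q)$-eigenspace of $\sigma(n(1))$. These eigenspaces are orthogonal. By \eqref{eq:F}, the vector $F_a(z):=F(z)_a$ is the part of \eqref{eq:coeff} with $m\equiv a\bmod q$.

We need some standard facts about the Bessel function, see \cite{Ba,BST}. Put
\[
H(x)=T^{\frac12}\Big(T^{\frac13}+\big\lvert2\pi\abs x-T\big\rvert\Big)^{-\frac12}e^{-\abs x/(2T)}.
\]
Then $\max_x\abs{W(x)}\gg T^{1/6}$, and
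\begin{equation}\label{eq:bessel}
U(x)^2\ll T^{-1}H(x)e^{-\abs x/(2T)}\qquad\text{if }T\geq2.
\end{equation}
Consequently $W(x)^2\ll H(x)\varrho(x/T)$ with $\varrho(x)=\abs xe^{-\abs x/2}$. For $T<2$ this remains true if we define $\varrho(x)=\abs x^{1/2}e^{-\abs x/2}$ instead, since $\abs{\Im t_\pi}\leq\frac7{64}$. The function $H$ is monotone on each of $O(1)$ intervals covering $\R$. It is $O(T^{1/3})$ and has integral $O(T)$. Thus
\begin{equation}\label{eq:Hsum}
\sum_{i\in\Z}\ \sup_{iy\leq x\leq(i+1)y}H(x)\ll T^{\frac13}+\frac Ty.
\end{equation}
By Cauchy--Schwarz we obtain, for any vectors $b(m)$,
\begin{multline}\label{eq:class}
\Big\lVert\sum_{0\neq m\equiv a\,(q)}b(m)W\Big(\frac{my}q\Big)e\Big(\frac{mx}q\Big)\Big\rVert^2\\
\ll\Big(T^{\frac13}+\frac Ty\Big)\sum_{0\neq m\equiv a\,(q)}\norm{b(m)}^2\varrho\Big(\frac{my}{qT}\Big).
\end{multline}
Finally, Lemma~\ref{lm:eighth} gives
\begin{equation}\label{eq:RS}
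\sum_{\substack{n\neq0\\(n,q)=1}}\frac{\abs{\lambda(n)}^2}{\abs n}\varrho\Big(\frac nX\Big)\lle\min(1,X)^{\frac12}\qquad\text{for }0<X\leq2qT.
\end{equation}

\subsection{Conclusion}

\begin{lemmy}\label{lm:whit}
For $z\in\Fc$ we have $\norm{F(z)}^2\lle T^{1/3}+T/y$.
\end{lemmy}
\begin{proof}
We have $\norm{F(z)}^2=\sum_a\norm{F_a(z)}^2$. Apply \eqref{eq:class} to each term and insert \eqref{eq:coeff}. Then use \eqref{eq:RS} with $X=qT/(sy)$, followed by \eqref{eq:wsum}.
\end{proof}

In the minimal case a large value of $F$ has to be spread over many classes $a$.

\begin{lemmy}\label{lm:flat}
In the minimal case, for $T\geq2$ and $z\in\Fc$ with $y\leq T^{2/3}$,
\[
\sum_{a\bmod q}\norm{F_a(z)}^8\lle (T/y)^4q^{-3}.
\]
\end{lemmy}
\begin{proof}
Put $X=qT/y\geq q$. By \eqref{eq:class}, \eqref{eq:coeff} and Lemma~\ref{lm:local},
\[
\norm{F_a(z)}^2\lle\frac{T}{yX}\sum_{sn\equiv a\,(q)}\abs{\lambda(n)}^2e^{-\abs{sn}/(2X)}.
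\]
The exponential weights in one class sum to $O(X/q)$. By H\"older's inequality,
\[
\sum_a\norm{F_a(z)}^8\lle\Big(\frac T{yX}\Big)^4\Big(\frac Xq\Big)^3\sum_{s}\sum_n\abs{\lambda(n)}^8e^{-\abs{sn}/(2X)}.
\]
The inner sum is $\lle X/s$ by Lemma~\ref{lm:eighth}, and $s$ runs over powers of $p$.
\end{proof}

\begin{lemmy}\label{lm:lower}
In the minimal case $T^{1/6}\lle\sup_{z\in\Hb}\norm{F(z)}$.
\end{lemmy}
\begin{proof}
By \eqref{eq:wsum} and Lemma~\ref{lm:local} there is an $s$ with $w(s)\gg1/\log(2q)$. Then $1\lle\norm{c(s)}$. In the identity
\[
c(s)W\Big(\frac{sy}q\Big)=\frac1q\int_0^qF(x+iy)e\Big(-\frac{sx}q\Big)dx
\]
we choose $y>0$ such that $\abs{W(sy/q)}\gg T^{1/6}$.
\end{proof}

\section{A bound via the pre-trace formula}

In this section $V$ is irreducible, $T\geq2$ and $z\in\Fc$. Put
\[
u(z,z')=\frac{\abs{z-z'}^2}{4\Im z\,\Im z'},\qquad M_z(r,\delta)=\{\gamma\in M(r)\colon u(\gamma z,z)\leq\delta\}.
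\]
We use the archimedean test function of \cite[Lemma~2.1]{Te}. It is a continuous function $k(u)$ supported in $[0,1]$ with
\begin{equation}\label{eq:k}
k(u)\ll\min\big(T,T^{\frac12}u^{-\frac14}\big).
\end{equation}
Its spherical transform $\hat k$ is non-negative on $\R\cup i[-\frac12,\frac12]$, and $\hat k(t_\pi)\gg1$.

\begin{lemmy}\label{lm:pretrace}
Let $A$ be a finite linear combination of the $\Tc_n$ on $L^2(\sigma)$. Write $AF=\lambda_AF$ and $A^*A=\sum_rc_r\Tc_r$. For every unit vector $v\in\C^d$,
\[
\abs{\lambda_A}^2\abs{\langle F(z),v\rangle}^2\ll\sum_r\frac{\abs{c_r}}{\sqrt r}\sum_{\gamma\in M(r)}\abs{k(u(\gamma z,z))}\,\abs{\langle\sigma(\gamma)v,v\rangle}.
\]
\end{lemmy}
\begin{proof}
Convolution with $k$ is a non-negative operator on $L^2(\sigma)$ that commutes with $A$. Its composition with $A^*A$ is non-negative, has $F$ as an eigenfunction, and has the continuous matrix-valued kernel
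\[
\mathcal{K}(z,z')=\frac12\sum_r\frac{c_r}{\sqrt r}\sum_{\gamma\in M(r)}k(u(\gamma z,z'))\sigma(\gamma)^{-1}.
\]
Hence $\mathcal{K}(z,z')-\operatorname{vol}(\Fc)^{-1}\hat k(t_\pi)\abs{\lambda_A}^2F(z)F(z')^*$ is also the kernel of a non-negative operator. Being continuous, it is a positive semi-definite matrix at $z'=z$. Evaluate this matrix at $v$.
\end{proof}

\subsection{Counting matrices}

For $\gamma=\left(\begin{smallmatrix}\alpha&b\\c&\delta\end{smallmatrix}\right)\in M(r)$ put $t=\alpha+\delta$, $j=\alpha-\delta$ and $\beta=(b+jx-cx^2)/y$. Then $g_z^{-1}\gamma g_z=\left(\begin{smallmatrix}\alpha-cx&\beta\\cy&\delta+cx\end{smallmatrix}\right)$. With $u=u(\gamma z,z)$ this gives
\begin{equation}\label{eq:u}
4ru=(j-2cx)^2+(\beta+cy)^2,\qquad 4r(1+u)=t^2+(\beta-cy)^2.
\end{equation}
The following is a variant of the counting results in \cite{IS,Te}.

\begin{lemmy}\label{lm:count}
For $0<\rho\leq1$ we have $\sharp M_z(r,\rho^2)\ll r^\epsilon(1+\rho r+\rho\sqrt r\,y)$.
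\end{lemmy}
\begin{proof}
We have $t^2-4r=j^2+4bc$. From \eqref{eq:u} we get $\abs t\leq3\sqrt r$ and
\begin{equation}\label{eq:body}
\abs c\leq\frac{3\sqrt r}y,\qquad\abs{j-2cx}\leq2\rho\sqrt r,\qquad\abs{b+jx+c(y^2-x^2)}\leq2\rho\sqrt r\,y.
\end{equation}
If $c=0$, there are $O(r^\epsilon)$ choices for $(\alpha,\delta)$ and $O(1+\rho\sqrt r\,y)$ for $b$. From now on let $c\neq0$.

Suppose first that $\rho\sqrt r\geq1$. Given $c$ there are $O(\rho\sqrt r)$ values of $j$. The congruence $t^2\equiv4r+j^2\bmod c$ has $O(\abs c^\epsilon c_0)$ solutions modulo $c$, where $c_0^2$ is the largest square dividing $c$. Each of these classes contains $O(\sqrt r/\abs c)$ admissible $t$. Since $(c,j,t)$ determines $\gamma$, the count is $\ll\rho r^{1+\epsilon}\sum_{0<c\ll\sqrt r}c_0/c\ll\rho r^{1+2\epsilon}$.

Now suppose that $\rho\sqrt r<1$. The vector $(c,j,b)$ determines $\gamma$ up to two choices. Let $\mathcal P\subset\R^3$ be the span of the vectors that occur. Recall that if the integer points of a symmetric convex body span $\R^n$, then their number is $O_n(\text{volume})$.

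If $\dim\mathcal P=3$, we apply this to the body \eqref{eq:body}. Its volume is $\ll\rho^2r^{3/2}\leq\rho r$.

If $\dim\mathcal P=2$ and $(0,0,1)\notin\mathcal P$, we project injectively to $(c,j)$. If $\dim\mathcal P=2$ and $(0,0,1)\in\mathcal P$, then $j$ is a fixed multiple of $c$ on $\mathcal P$, and we project injectively to $(c,b)$. In both cases the images span $\R^2$, and by \eqref{eq:body} they lie in a symmetric parallelogram of area $O(\rho r)$.

If $\dim\mathcal P=1$, then $(c,j,b)$ is $m$ times a fixed primitive vector, with $0<\abs m\ll\sqrt r$. So $t^2-Dm^2=4r$ for a fixed integer $D\ll r$. For $D\neq0$ the divisor bound in $\Q(\sqrt D)$ shows that there are $O(r^\epsilon)$ solutions of this size. For $D=0$ we have $t^2=4r$. Then \eqref{eq:u} gives $\abs{\beta\pm cy}\leq2\rho\sqrt r<2$, so $c\ll1$ and $m\ll1$.
\end{proof}

\subsection{The amplifier}

Let $L_0=C_\epsilon(qT)^\epsilon$ with $C_\epsilon$ large. For $X\geq L_0$ the interval $(X,2X]$ contains $\gg X/\log X$ primes not dividing $q$. Let $L$ satisfy
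\begin{equation}\label{eq:L}
\max(y,L_0)\leq L\leq T.
\end{equation}
Fix a sufficiently small absolute constant $0<c_*\leq\frac12$. Put $L_1=c_*\sqrt y$ if this is at least $L_0$, and $L_1=1$ otherwise. Put $L_2=L/L_1$, so that $L_2\geq\max(2L_1,L_0)$. Define
\[
S_i=\{l^{\nu_i}\colon l\text{ prime},\ L_i<l\leq2L_i,\ l\nmid q\},
\]
except that $S_1=\{1\}$ if $L_1=1$. Since $\abs{\lambda(l)}+\abs{\lambda(l^2)}\geq1$, we can choose $\nu_i\in\{1,2\}$ such that $L_i\lle\sum_{n\in S_i}\abs{\lambda(n)}$.

Let $S=S_1S_2$ and $A=\sum_{n\in S}x_n\Tc_n$, where the $x_n$ have modulus one and are chosen so that $\lambda_A=\sum_{n\in S}\abs{\lambda(n)}$. By multiplicativity $L\lle\lambda_A$. Put
\[
\mu_r=\sharp\{(m,n,h)\colon m,n\in S,\ h\mid(m,n),\ mn=rh^2\}.
\]
The centre acts in $\sigma$ by scalars. So \eqref{eq:hecke} gives $A^*A=\sum_rc_r\Tc_r$ with $\abs{c_r}\leq\mu_r$. Treating $S_1$ and $S_2$ separately one finds
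\begin{equation}\label{eq:mu}
\mu_r=0\text{ unless }r\ll L^4,\qquad\sum_r\mu_r\ll L^2,\qquad\sum_r\frac{\mu_r}{\sqrt r}\ll L.
\end{equation}

\subsection{The mean square of a matrix coefficient}

For a unit vector $v\in\C^d$ and $j\in\Z$ define
\[
R(j)=\sum_{a\bmod q}\norm{v_a}^2\norm{v_{a+j}}^2,\qquad E=1+\frac{\min(y,qR(0))}{\sqrt y}+yR(0).
\]
Note that $R(j)\leq R(0)\leq1$ and $\sum_{j\bmod q}R(j)=1$. In particular $E\ll y$. The following is our key estimate.

\begin{lemmy}\label{lm:key}
For every unit vector $v$ we have
\[
Q:=\sum_r\frac{\mu_r}{\sqrt r}\sum_{\gamma\in M_z(r,1)}\abs{\langle\sigma(\gamma)v,v\rangle}^2\lle\frac{L^4}d+L^2E.
\]
\end{lemmy}
\begin{proof}
\emph{Step 1: a Poincar\'e series.} Let $\tau=\sigma\otimes\overline\sigma$, on which the centre acts trivially. Fix a smooth, compactly supported $\psi\geq0$ on $[0,\infty)$ with $\psi=1$ on $[0,8]$. Define $P\in L^2(\tau)$ by
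\[
P(z')=\sum_{\gamma\in\Gamma}\psi(u(\gamma z',z))\,\tau(\gamma)^{-1}(v\otimes\overline v).
\]
Unfolding gives
\begin{equation}\label{eq:unfold}
\langle\Tc_rP,P\rangle=\frac2{\sqrt r}\sum_{\gamma\in M(r)}\Psi(u(\gamma z,z))\abs{\langle\sigma(\gamma)v,v\rangle}^2,
\end{equation}
where $\Psi$ is the convolution of the point-pair invariant $\psi$ with itself. It is non-negative, bounded and compactly supported, and $\Psi\gg1$ on $[0,1]$.

Put $B_i=\sum_{n\in S_i}\Tc_n$. By \eqref{eq:hecke} these are commuting self-adjoint operators on $L^2(\tau)$, and $(B_1B_2)^2=\sum_r\mu_r\Tc_r$. Hence
\begin{equation}\label{eq:QB}
Q\ll\norm{B_2B_1P}^2.
\end{equation}
Only $O(y)$ elements of $\Gamma$ satisfy $u(\gamma z,z)\ll1$. So unfolding also gives $\norm P^2+\norm{\Delta P}^2\ll y$, where $\Delta$ is the Laplacian.

\emph{Step 2: the short scale.} We claim that
\begin{equation}\label{eq:B1}
\norm{B_1P}^2\lle L_1^2E.
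\end{equation}
If $L_1=1$, then $y\lle1$ and this is clear. Otherwise every $r$ occurring in $B_1^2$ satisfies $\sqrt r\leq4c_*^2y$. By \eqref{eq:u}, the matrices contributing to \eqref{eq:unfold} have $\abs cy\ll\sqrt r$. As $c_*$ is small, they are of the form
\[
\gamma=\pm\begin{pmatrix}\alpha&b\\0&\delta\end{pmatrix},\qquad\alpha\delta=r,\quad\alpha\asymp\delta\asymp\sqrt r,\quad b\ll\sqrt r\,y.
\]
The operator $\sigma(\operatorname{diag}(\alpha,\delta))$ maps the $e(\alpha h/q)$-eigenspace of $\sigma(n(1))$ to the $e(\delta h/q)$-eigenspace. Modulo $q$ we have $\gamma\equiv\pm n(b\delta^{-1})\operatorname{diag}(\alpha,\delta)$. Therefore
\[
\abs{\langle\sigma(\gamma)v,v\rangle}=\Big\lvert\sum_{h\bmod q}g_he\Big(\frac{bh}q\Big)\Big\rvert,\qquad\abs{g_h}\leq\norm{v_{\alpha h}}\norm{v_{\delta h}},
\]
where $g_h$ does not depend on $b$.

Let $Y=y\max(\alpha,\delta)$. We majorise the range of $b$ by $f(b/Y)$, for a fixed Schwartz function $f\geq0$ whose Fourier transform is supported in $[-1,1]$. Poisson summation yields
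\[
\sum_b\abs{\langle\sigma(\gamma)v,v\rangle}^2\ll Y\sum_{\abs j\leq q/Y}\sum_{h\bmod q}\abs{g_hg_{h+j}}\leq Y\sum_{\abs j\leq q/Y}\big(R(\alpha j)+R(\delta j)\big).
\]
Consequently
\[
\langle\Tc_rP,P\rangle\ll y\sum_{\substack{\alpha\mid r\\\alpha\asymp\sqrt r}}\ \sum_{\substack{\abs j\leq q/y\\\alpha\mid j}}R(j).
\]
Here $r$ has $O(1)$ divisors. Put $\eta=y\sum_{0<\abs j\leq q/y}R(j)$, so that $\eta\leq2\min(y,qR(0))$.

Now expand $B_1^2$ as a sum over pairs of primes $l,l'$. The pairs with $l=l'$ contribute $O(L_1(yR(0)+\eta))$. If $l\neq l'$, then $r=(ll')^{\nu_1}$ and $\alpha\gg L_0$, so $\alpha>1$. Thus $l$ or $l'$ divides $j$. A non-zero $j$ in our range has $O(\log2q)$ prime factors. Altogether
\[
\norm{B_1P}^2\ll L_1^2yR(0)+L_1\eta\log(2q).
\]
Since $L_1\asymp\sqrt y$, this proves \eqref{eq:B1}.

\emph{Step 3: the long scale.} The coordinates of elements of $L^2(\tau)$ lift to $K(q)$-invariant functions in $L^2(Z(\A)G(\Q)\backslash G(\A))$. Accordingly we split $L^2(\tau)$ into three orthogonal Hecke-stable parts and estimate their contributions to \eqref{eq:QB}. On the whole space we have the trivial bound $\norm{B_2B_1}\ll\sum_{n\in S}\sqrt n\ll L^2$.

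The first part is the residual spectrum, which corresponds to the constant functions on $\Hb$. The projection $P_0$ of $P$ to it is a fixed multiple of the average of $v\otimes\overline v$ over $\SL_2(\Z/q\Z)$. Thus
\[
\norm{P_0}^2\ll\frac1{\sharp\SL_2(\Z/q\Z)}\sum_{g\in\SL_2(\Z/q\Z)}\abs{\langle\sigma(g)v,v\rangle}^2.
\]
This average is unchanged if we adjoin the centre to the group, and the resulting subgroup has index $O(q^\epsilon)$ in $G(\Z/q\Z)$. The average over $G(\Z/q\Z)$ is $1/d$ by Schur orthogonality. So this part contributes $\lle L^4/d$.

The second part is the cuspidal spectrum with spectral parameter larger than $L^2$. It contributes $\ll L^4\cdot L^{-8}\norm{\Delta P}^2\ll1$.

The third part consists of the remaining cusp forms and the continuous spectrum. On it $B_2$ has norm $\lle L_2$. For cusp forms this follows from the first moment bound in Lemma~\ref{lm:eighth} if $\nu_2=1$, and from the second moment bound and $\abs{\lambda_{\pi'}(l^2)}\leq1+\abs{\lambda_{\pi'}(l)}^2$ if $\nu_2=2$. On unitary Eisenstein series the eigenvalues of $\Tc_l$ and $\Tc_{l^2}$ are at most $3$ in modulus. By \eqref{eq:B1} this part contributes $\lle L_2^2L_1^2E=L^2E$.
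\end{proof}

We arrive at the main estimate of this section.

\begin{lemmy}\label{lm:amp}
Assume \eqref{eq:L} and $F(z)\neq0$, and form $E$ with $v=F(z)/\norm{F(z)}$. Then
\[
\norm{F(z)}^2\lle\frac TL+\frac{T^{\frac12}L^2}{d^{\frac12}}+T^{\frac12}LE^{\frac12}.
\]
\end{lemmy}
\begin{proof}
By Lemma~\ref{lm:count}, \eqref{eq:mu} and $y\leq L$,
\[
N(\rho):=\sum_r\frac{\mu_r}{\sqrt r}\sharp M_z(r,\rho^2)\lle L+\rho L^4.
\]
We apply Lemma~\ref{lm:pretrace}. The matrices with $u(\gamma z,z)\leq L^{-6}$ contribute $\ll TN(L^{-3})\lle TL$. For the others, \eqref{eq:k} and a dyadic decomposition give
\[
\sum_r\frac{\mu_r}{\sqrt r}\sum_{\substack{\gamma\in M(r)\\u(\gamma z,z)>L^{-6}}}\abs{k(u(\gamma z,z))}^2\lle\max_{L^{-3}\leq\rho\leq1}\frac T\rho N(\rho)\lle TL^4.
\]
By Cauchy--Schwarz we find $L^2\norm{F(z)}^2\lle TL+(TL^4Q)^{1/2}$. It remains to insert Lemma~\ref{lm:key}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:main} and \ref{th:general}]
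The lower bounds follow from \eqref{eq:domain} and Lemma~\ref{lm:lower}. For the upper bounds put
\[
L=\min\big((dT)^{\frac16},T^\theta\big),
\]
where $\theta=\frac15$ in general, $\theta=\frac14$ on a compact set, and $\theta=\frac7{30}$ in the minimal case. Since $dT/L\leq(dT)^{5/6}+dT^{1-\theta}$, it suffices to prove
\begin{equation}\label{eq:goal}
\norm{F(z)}^2\lle T/L
\end{equation}
for $z\in\Fc$, with $y\ll1$ in the compact case.

If $T<2$, $L<L_0$ or $y>L$, then \eqref{eq:goal} follows from Lemma~\ref{lm:whit}. So we may assume $T\geq2$ and \eqref{eq:L}, and of course also $\norm{F(z)}^2\geq T/L$. The second term in Lemma~\ref{lm:amp} is at most $T/L$, because $L\leq(dT)^{1/6}$. The third is acceptable provided that
\begin{equation}\label{eq:need}
L^4E\lle T.
\end{equation}
In general $E\ll y\leq L$, and on a compact set $E\ll1$. This gives \eqref{eq:need} in the first two cases.

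In the minimal case we use $\sum_a\norm{v_a}^2=1$, H\"older's inequality and Lemma~\ref{lm:flat} to get
\[
R(0)\leq\Big(\sum_a\norm{v_a}^8\Big)^{\frac13}\lle\frac1q\Big(\frac{T}{y\norm{F(z)}^2}\Big)^{\frac43}\leq\frac1q\Big(\frac Ly\Big)^{\frac43}.
\]
The function $y^{-1/2}\min(y,(L/y)^{4/3})$ attains its maximum $L^{2/7}$ at $y=L^{4/7}$. As $d\asymp q$, we obtain $E\lle L^{2/7}+L^{4/3}/d$. Thus $L^4E\lle L^{30/7}+L^6/d\ll T$, which is \eqref{eq:need}.
\end{proof}

\section{A bound on average}

In this section $\lle$ allows factors $(qT_0)^{O(\epsilon)}$, and $\pi$ runs over $\mathcal A=\mathcal A(q,T_0)$, so that $\lambda(n)$ is real. We apply the spectral large sieve \cite[Theorem~2]{DI} to the newforms of each level dividing $q^2$ and remove the harmonic weights by $L(1,\pi,\operatorname{Ad})\lle1$. For $X\lle(qT_0)^2$ this gives
\begin{equation}\label{eq:sieve}
\sum_{\pi\in\mathcal A}\Big\lvert\sum_{n\leq X,\ (n,q)=1}a_n\lambda_\pi(n)\Big\rvert^2\lle(qT_0)^2\sum_n\abs{a_n}^2.
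\end{equation}
In particular $\sharp\mathcal A\lle(qT_0)^2$. For $q=1$ Theorem~\ref{th:average} now follows from Lemma~\ref{lm:whit}, so let $q\geq2$.

Put $I=T_0(qT_0)^\epsilon$ and $\langle i\rangle=1+\abs i$. For integers $i\neq j$ in $[-I,I]$ define
\[
C_{ij}(\pi)=\max_{1\leq A<q}\Big\lvert\sum_{\substack{1\leq a\leq A\\(a,q)=1}}\lambda(a+iq)\lambda(a+jq)\Big\rvert,\qquad C(\pi)^2=\sum_{i\neq j}\frac{C_{ij}(\pi)^2}{\langle i\rangle\langle j\rangle}.
\]

\begin{lemmy}\label{lm:shift}
We have $\norm{\Phi_\pi}_\infty^2\lle qT^{1/3}+TC(\pi)$.
\end{lemmy}
\begin{proof}
By Lemma~\ref{lm:whit} and \eqref{eq:domain} we could work with $F$, but it is simpler to use a majorant that does not involve the Kirillov model. Put
\[
\Sigma(z)=\sum_{a\in(\Z/q\Z)^\times}\Big\lvert\sum_{n\equiv a\,(q)}\frac{\lambda(n)}{\sqrt{\abs n}}W\Big(\frac{ny}q\Big)e\Big(\frac{nx}q\Big)\Big\rvert^2.
\]
The number $\Phi_\pi(z)$ is the maximum of $\abs{\phi(z)}$ over unit vectors $\phi\in\pi^{K(q)}$. For these, $\xi_\phi(sn/q)$ depends only on $s$ and the class $a$ of $n$, and $\sum_{s,a}\abs{\xi_\phi(sa/q)}^2=\sharp(\Z/q\Z)^\times$. So \eqref{eq:whit} and Cauchy--Schwarz give
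\[
\Phi_\pi(z)^2\lle q\sum_{s\mid q^\infty}\Sigma(sz).
\]
For $y\geq\sqrt3/2$, \eqref{eq:class} and \eqref{eq:RS} show that $\Sigma(z)\lle(T^{1/3}+T/y)\min(1,qT/y)^{1/2}$. By Rankin's trick $\sum_{s\mid q^\infty}\min(1,qT/s)^{1/2}\lle1$. It therefore suffices to prove
\[
\Sigma(z)\lle T^{\frac13}+TC(\pi)/q\qquad\text{for }T\geq2\text{ and }\sqrt3/2\leq y\leq T^{2/3}.
\]

Write $U_i(\theta)=U((i+\theta)y)$ for $\theta\in J=[\frac1q,1-\frac1q]$. Opening the square gives
\[
\Sigma(z)=\frac yq\sum_{i,j\in\Z}e((i-j)x)\sum_{\substack{1\leq a<q\\(a,q)=1}}\lambda(a+iq)\lambda(a+jq)U_i\Big(\frac aq\Big)U_j\Big(\frac aq\Big).
\]
The terms with $i=j$ contribute $\lle T^{1/3}$, by \eqref{eq:RS} and $H\ll T^{1/3}$. Those with $\max(\abs i,\abs j)>I$ contribute $O_\epsilon(1)$ by \eqref{eq:bessel}.

For the other terms put $\alpha_i=\sup_J\abs{U_i}$ and $\beta_i=\int_J\abs{U_i'}$. From \eqref{eq:bessel} and \eqref{eq:Hsum} we get
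\[
\sum_i\langle i\rangle\alpha_i^2\ll\frac Ty\cdot\frac1T\cdot\frac Ty=\frac T{y^2}.
\]
Bessel's differential equation implies, for $x>0$,
\[
(xU'(x))^2=(4\pi^2x^2-t_\pi^2)U(x)^2+8\pi^2\int_x^\infty x'U(x')^2dx'.
\]
By \eqref{eq:bessel} the right hand side is $O(T)$. Hence $\beta_i\ll T^{1/2}\langle i\rangle^{-1}\log q$, and $\sum_{\abs i\leq I}\langle i\rangle\beta_i^2\lle T$. By partial summation in $a$ and Cauchy--Schwarz in $(i,j)$, the remaining terms are at most
\[
\frac yq\sum_{i\neq j}(\alpha_i\alpha_j+\beta_i\alpha_j+\alpha_i\beta_j)C_{ij}(\pi)\lle\frac yq\cdot T^{\frac12}\cdot\frac{T^{\frac12}}y\cdot C(\pi).\qedhere
\]
\end{proof}

\begin{lemmy}\label{lm:variance}
We have $\sum_{\pi\in\mathcal A}C(\pi)^2\lle q^3T_0^2$.
\end{lemmy}
\begin{proof}
Fix $i\neq j$. For $1\leq a<q$ coprime to $q$ the Hecke relations give
\[
\lambda(a+iq)\lambda(a+jq)=\pm\sum_{h\mid(i-j,\,a+iq)}\lambda\Big(\frac{\abs{(a+iq)(a+jq)}}{h^2}\Big),
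\]
with a sign that is independent of $a$. There are $\lle1$ divisors $h$ of $i-j$. For each of them the arguments on the right are $\lle(qT_0)^2$, and each argument arises from at most two $a$. So for any interval $\mathcal I$ of integers in $[1,q)$, \eqref{eq:sieve} gives
\[
\sum_{\pi\in\mathcal A}\Big\lvert\sum_{a\in\mathcal I,\ (a,q)=1}\lambda(a+iq)\lambda(a+jq)\Big\rvert^2\lle(qT_0)^2\,\sharp\mathcal I.
\]
Every initial segment is a disjoint union of $O(\log q)$ dyadic intervals, and the lengths of all dyadic intervals in $[1,q)$ sum to $O(q\log q)$. Hence $\sum_\pi C_{ij}(\pi)^2\lle q^3T_0^2$. Now sum over $i$ and $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:average} and Corollary~\ref{cor}]
Lemmas~\ref{lm:shift} and \ref{lm:variance} give
\[
\sum_{\pi\in\mathcal A}\norm{\Phi_\pi}_\infty^4\lle(qT_0)^2q^2T_0^{\frac23}+q^3T_0^4,
\]
which is the theorem.

In the corollary the lower bound holds without exception by Theorem~\ref{th:main}. The character $\omega_\pi$ corresponds to an even Dirichlet character modulo $q$. As $p$ is odd, $\omega_\pi=\chi^{-2}$ for some $\chi$ of conductor dividing $q$. The twist $\pi\otimes\chi$ has trivial central character and the same function $\Phi$.

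Its conductor divides $q^2$. Indeed, if $\pi_p$ is a principal series, both inducing characters of the twist have conductor exponent at most $m$. Otherwise $\pi_p$ has conductor exponent $n_\pi\leq2m$ by \cite[Lemma~2.2]{As}, and that of the twist is at most $\max(n_\pi,2m)$ by \cite[Proposition~3.4]{Tu}.

So each twist class has a representative in $\mathcal A$. For $q\geq T_0^{4/3}$ we have $qT_0^2\leq q^2T_0^{2/3}$. Since $d\asymp q$ and $T\asymp T_0$, the theorem shows that the number of classes with $\norm\Phi_\infty>d^{1/2}T^{1/6}(dT)^\delta$ is $\lle(qT_0)^{2-4\delta}$.
\end{proof}

\end{document}
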